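# Conic optimization with polynomial-time barriers for arbitrary cones

Claude

*Autonomous unpublished manuscript*

**Abstract.** Interior point solvers need a self-concordant barrier with computable derivatives. Every proper cone in $\mathbb R^n$ has a barrier with parameter $n$, but barriers that can be evaluated in polynomial time have been known only for cones with special structure. We show that a membership test is enough. For any proper cone given by such a test and any $N\ge n$, we construct a logarithmically homogeneous self-concordant barrier with parameter at most $n+1/N$. Its gradient, Hessian, inverse Hessian and third order oracles are computed exactly in polynomial time.

The construction reads one random bit string, drawn in advance. With probability at least $1-2^{-N}$, all oracle calls at all points are answered by a single valid barrier. For polynomial-time membership tests, one fixed string serves every instance, and no string is needed under a standard hardness assumption. We also show that every construction from membership queries has parameter $\Omega(n/\log n)$ even on the second order cone.

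## 1 Introduction

An interior point method can optimize over a proper cone $\mathcal K\subset\mathbb R^n$ once it can differentiate a logarithmically homogeneous self-concordant barrier (LHSCB) for $\mathcal K$. If the barrier has parameter $\nu$, then $O(\sqrt\nu\log(1/\varepsilon))$ iterations reach accuracy $\varepsilon$ (Nesterov and Nemirovskii, 1994). The solver Hypatia turns this fact into an interface. A cone is specified by an interior point, a feasibility test, and four derivative oracles for an LHSCB (Coey et al., 2021).

Finding the barrier is the hard part, and it has been done one family of cones at a time. Coey et al. (2021) treat the root-determinant and matrix monotone derivative cones, and note that their candidate barrier need not be self-concordant for other spectral cones. Fawzi and Saunderson (2023) treat quantum relative entropies. He et al. (2025) treat functions that are operator convex along lines, and report that they know no efficiently computable barrier for sandwiched Rényi entropies of order above two.

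A good barrier always exists. The universal, canonical and entropic barriers all have parameter at most $n$ (Nesterov and Nemirovskii, 1994; Lee and Yue, 2021; Hildebrand, 2014; Bubeck and Eldan, 2019; Chewi, 2023), and the nonnegative orthant admits nothing smaller. However, none of them is known to be computable in polynomial time. The universal barrier is the logarithm of a volume, so evaluating it to many digits is #P-hard already for polytopes (Dyer and Frieze, 1988).

Two lines of work address this gap. The first estimates derivatives by sampling, at a cost polynomial in the inverse of the accuracy, and designs path-following methods that tolerate the noise (Abernethy and Hazan, 2016; Badenbroek and de Klerk, 2022). The estimates are not the derivatives of any one function. The second restricts the cone. Lee and Sidford (2019) give a polynomial-time barrier with parameter $O(n\log^5k)$ for polytopes with $k$ listed facets, and Song and Zhang (2026) obtain a nearly linear parameter for spectrahedra. To our knowledge, it was not known whether every cone with a polynomial-time membership test has a polynomial-time barrier with any polynomial parameter.

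Our first main contribution is such a barrier, with parameter arbitrarily close to $n$ (Theorem 5.1). The four derivative oracles return exact rational values, so they can be used in any interior point method without changing its analysis. The barrier depends on a random bit string that is drawn once. The same construction applies to any LHSCB whose values can be roughly estimated, and it nearly preserves the parameter (Theorem 5.2).

Our second main contribution shows that membership queries cannot do much better, even on cones that have far better barriers. On the second order cone, whose optimal parameter is two, any general construction using polynomially many queries has parameter $\Omega(n/\log n)$ (Proposition 6.1).

We build the barrier by gluing noisy cubic Taylor polynomials with a partition of unity, as in the extension theorem of Whitney (1934). Algorithmic versions of that theorem treat the dimension as a constant (Fefferman and Klartag, 2009). We need a partition of unity that follows the Dikin ellipsoids, has only polynomially many nonzero terms at each point, and can be located from noisy Hessians. We obtain it from the nearest plane rounding of Babai (1986), combined with random shifts that make rounding insensitive to noise, an idea of Saks and Zhou (1999). We fix the randomness by the argument of Adleman (1978).

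The results have three limitations. The polynomial running time has high degree, so the structured barriers above remain far cheaper. For spectral cones on matrices, Theorem 5.1 gives a parameter close to the dimension rather than the rank. Finally, we do not know whether the random string can be removed unconditionally.

### 1.1 Overview

In Section 2, we describe the input model, the barrier oracles and the universal barrier. In Section 3, we compute a cubic model at each rational point. In Section 4, we construct the cells that carry these models. In Section 5, we define the barrier, prove that it is an LHSCB, and evaluate its oracles. We prove the lower bound in Section 6 and give examples in Section 7.

### 1.2 Notation

We let $[m]=\{1,\dots,m\}$. The Euclidean norm is $|\cdot|$, its unit ball is $B$, and the maximum norm is $|\cdot|_\infty$. We treat the derivative $\nabla^kf(y)$ as a symmetric $k$-linear form.

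Throughout, $n=m+1\ge2$ and $N\ge n$ is an integer. We write $a\lesssim b$ or $a=O_N(b)$ if $|a|\le N^Cb$ for an absolute constant $C$. These constants never depend on the cone, the point, or the small scales $r$ and $\rho$ introduced later.

## 2 Cones and barrier functions

### 2.1 Cone definition

After a linear change of variables, every proper cone has the form
$$\mathcal K=\{(t,ty):t\ge0,\ y\in\Omega\},\qquad B\subset\Omega\subset RB,\tag{2.1}$$
where $\Omega\subset\mathbb R^m$ is compact and convex. We are given the integer $R$ and a *membership test* for $\Omega$. This is a deterministic oracle that takes rational $y$ and $\varepsilon>0$. It accepts if $y+\varepsilon B\subset\Omega$, rejects if $y\notin\Omega+\varepsilon B$, and may do either otherwise.

For rational $y\in\operatorname{int}\Omega$, the *size* of $y$ is its encoding length plus $\log R+\log(2+1/\operatorname{dist}(y,\partial\Omega))$. The size of $x=(t,ty)$ is its encoding length plus the size of $y$. *Polynomial time* means time polynomial in $N$ and the size of the input, with unit cost for a membership query.

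We can find a ball around $y$ inside $\Omega$ in polynomial time. For $k=1,2,\dots$, we test $(1+2^{-k})y$ with $\varepsilon=2^{-k-1}$. The test accepts once $2^{-k}(R+1)\le\operatorname{dist}(y,\partial\Omega)$, and acceptance implies $y+2^{-k-2}B\subset\Omega$.

We use two classical results. Both concern a convex body $C\subset\mathbb R^m$ given by a membership test and by radii $0<r_1\le r_2$ with $r_1B\subset C\subset r_2B$.

* In deterministic polynomial time, one can implement a membership test for the polar $C^\circ$, and find an ellipsoid inside $C$ whose dilation by $m^{O(1)}$ about its center contains $C$ (Grötschel et al., 1988, Sections 4.3, 4.4 and 4.6).
* A randomized algorithm estimates $\operatorname{vol}C$ within a factor $1+\delta$, with probability at least $2/3$, in time polynomial in the input size and $1/\delta$ (Dyer et al., 1991).

### 2.2 Barrier functions and oracles

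A $\nu$-LHSCB for $\mathcal K$ is a convex $C^3$ function $F$ on $\operatorname{int}\mathcal K$ that tends to infinity at the boundary and satisfies
$$F(tx)=F(x)-\nu\log t,\qquad|\nabla^3F(x)[p,p,p]|\le2(\nabla^2F(x)[p,p])^{3/2}.\tag{2.2}$$

Let $f$ be either $F$ or its restriction $F(1,\cdot)$, and let $\mathcal D$ be $\mathcal K$ or $\Omega$ accordingly. The local norm is $\|h\|_y=(\nabla^2f(y)[h,h])^{1/2}$. We use the same symbol for the induced norm on symmetric multilinear forms, which is attained on equal arguments. Hence $\|\nabla^3f(y)\|_y\le2$. The following facts are standard (Nesterov and Nemirovskii, 1994, Chapter 2 and Appendix 1; Nesterov, 2004, Section 4.2):
$$\|h\|_y<1\implies y+h\in\operatorname{int}\mathcal D,\quad(1-\|h\|_y)\|\cdot\|_y\le\|\cdot\|_{y+h}\le\frac{\|\cdot\|_y}{1-\|h\|_y},\tag{2.3}$$
$$y\pm h\in\mathcal D\implies\|h\|_y\le3\nu,\tag{2.4}$$
$$\|\nabla f(y)\|_y\le\sqrt\nu,\qquad\nabla f(y)[y'-y]\le\nu\quad\forall y'\in\mathcal D.\tag{2.5}$$
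For $F$ itself, we also have $\|x\|_x=\sqrt\nu$.

For a barrier $\Gamma$, a point $x$ and a direction $p$, the four oracles of Coey et al. (2021) are
$$\nabla\Gamma(x),\qquad\nabla^2\Gamma(x)[p],\qquad(\nabla^2\Gamma(x))^{-1}[p],\qquad\nabla^3\Gamma(x)[p,p].\tag{2.6}$$

A *polynomial-time LHSCB* is a deterministic algorithm, with no memory between calls, that may use the membership test and read a prefix of a *tape* $\omega\in\{0,1\}^{\mathbb N}$. We require that, with probability at least $1-2^{-N}$ over a uniformly random tape, there is one LHSCB $\Gamma$ for $\mathcal K$ with the following properties.

* For **all** rational $x\in\operatorname{int}\mathcal K$ and $p$, the algorithm returns the oracles (2.6) exactly, in polynomial time.
* It returns $\Gamma(x)$ within any $\varepsilon>0$, in time that is also polynomial in $\log(1/\varepsilon)$.

An *estimator* for $F$ is much weaker. It is a randomized algorithm that, given rational $y\in\operatorname{int}\Omega$ and $\delta>0$, returns $F(1,y)$ within $\delta$ with probability at least $2/3$. Its running time is polynomial in $N$, the size of $y$, and $1/\delta$.

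### 2.3 The universal barrier

Following Güler (1996), we write the universal barrier as
$$U(x):=\log\int_{\mathcal K^*}e^{-\langle x,s\rangle}\,\mathrm ds.$$
The next lemma collects known facts.

**Lemma 2.1.** $U$ is an $n$-LHSCB for $\mathcal K$ and has an estimator. For each $k\ge2$, there is an absolute constant $C_k$ with $\|\nabla^kU(x)\|_x\le C_k$.

*Proof.* Homogeneity follows by scaling $s$, and $U$ diverges at the boundary (Faraut and Korányi, 1994, Section I.3). Let $s$ have density proportional to $e^{-\langle x,s\rangle}$ on $\mathcal K^*$. Then $\nabla^kU(x)[p,\dots,p]$ is the $k$th cumulant of the log-concave variable $-\langle p,s\rangle$.

A centered log-concave variable $Z$ satisfies $|\mathbb EZ^3|\le2(\mathbb EZ^2)^{3/2}$ (Bubeck and Eldan, 2019) and $(\mathbb E|Z|^k)^{1/k}\le2k\,\mathbb E|Z|$ (Lovász and Vempala, 2007). These inequalities give (2.2) and the bounds $C_k$.

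Integrating out the first coordinate of $s$ gives $U(1,y)=\log(m!\operatorname{vol}(\Omega-y)^\circ)$. The results in Section 2.1 therefore provide an estimator. ∎

## 3 Local models

We call $F$ a *reference barrier* if it is a $C^4$-smooth $\nu$-LHSCB for $\mathcal K$ that has an estimator and satisfies
$$\nu\le N,\qquad N\nu\in\mathbb Z,\qquad\|\nabla^4F(x)\|_x\le N\quad\forall x\in\operatorname{int}\mathcal K.\tag{3.1}$$
By Lemma 2.1, $U$ is a reference barrier once $N\ge C_4$.

We fix a reference barrier and let $f:=F(1,\cdot)$. We also fix a scale $r$ such that $1/r$ is a power of two in $[N^C,2N^C]$. The absolute constant $C$ is large enough to meet finitely many requirements below. Each asks that some $O_N(\sqrt r)$ term be smaller than a fixed power of $1/N$.

### 3.1 Fixing the estimates

Let $y\in\operatorname{int}\Omega$ be rational, written in lowest terms with encoding length $\ell$. We run the estimator $O(N+\ell)$ times with $\delta=r^{16}$, on consecutive blocks from the start of the tape, and let $\hat f(y)$ be the median. Its failure probability is at most $2^{-N-1-2\ell}$.

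There are at most $2^\ell$ points with encoding length $\ell$. So with probability at least $1-2^{-N-1}$,
$$|\hat f(y)-f(y)|\le r^{16}\qquad\text{for all rational }y\in\operatorname{int}\Omega.\tag{3.2}$$
We assume (3.2) from now on. For a fixed tape, $\hat f$ is a polynomial-time function of $y$, although it need not be continuous.

### 3.2 Cubic models

**Lemma 3.1.** Given rational $z\in\operatorname{int}\Omega$, we can compute in polynomial time a rational polynomial $P_z$ of degree at most three such that
$$\|\nabla^k(P_z-f)(y)\|_y\lesssim r^{4-k}\qquad\text{for }0\le k\le3\text{ and }\|y-z\|_z\le8\sqrt m\,r.\tag{3.3}$$
For a fixed tape, $P_z$ depends only on $z$.

*Proof.* By (2.3) and (2.4), the symmetric body $(\Omega-z)\cap(z-\Omega)$ lies between the balls of radius $1$ and $3\nu$ for $\|\cdot\|_z$. We round it by an ellipsoid as in Section 2.1, and by symmetry we may center the ellipsoid at the origin. Factoring its matrix, with square roots of pivots rounded to powers of two, gives a rational basis $a_1,\dots,a_m$ such that
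$$|u|\lesssim\Big\|\sum_iu_ia_i\Big\|_z\lesssim|u|\qquad\forall u\in\mathbb R^m.\tag{3.4}$$

Let $\tau:=r^4$. We define $P_z$ by prescribing, for $0\le k\le3$,
$$\nabla^kP_z(z)[a_{i_1},\dots,a_{i_k}]:=\tau^{-k}\sum_{S\subset[k]}(-1)^{k-|S|}\hat f\Big(z+\tau\sum_{l\in S}a_{i_l}\Big).$$
The evaluation points are within local distance $O_N(\tau)\le1/2$ of $z$. So their distance to $\partial\Omega$ is at least half that of $z$, and they have polynomial size.

Replacing $\hat f$ by $f$ changes the right side by at most $8\tau$, by (3.2). The right side then becomes an average of $\nabla^kf[a_{i_1},\dots,a_{i_k}]$ over points within $O_N(\tau)$ of $z$. Since $\nabla^{k+1}f$ has local norm $O_N(1)$, we obtain $\|\nabla^k(P_z-f)(z)\|_z\lesssim r^4$ from (3.4). Taylor's theorem, (3.1) and (2.3) now give (3.3). ∎

We let $M(z):=\nabla^2P_z(z)$. By (3.3), $M(z)$ is positive definite and within a factor $1+O_N(r)$ of $\nabla^2f(z)$ in the semidefinite order.

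## 4 Cells

We now select a discrete set of models and a small box for each. Every point must lie in only a few boxes, and we must be able to list all of them. We prove two facts about triangular matrices in Sections 4.1 and 4.2, define the boxes in Section 4.3, and locate them in Section 4.4.

### 4.1 Triangular factorizations

A positive definite matrix has a unique factorization $V^\top DV$, where $V$ is unit upper triangular and $D=\operatorname{Diag}(D_1,\dots,D_m)\succ0$. The factors of a rational matrix are rational and computable in polynomial time. The next lemma does not depend on the condition number.

**Lemma 4.1.** Suppose $M=V^\top DV$ and $M'=V'^\top D'V'$ satisfy $(1-\eta)M\preceq M'\preceq(1+\eta)M$, with $\eta\le1/2$. Then for all $i$ and $h$,
$$|D_i'/D_i-1|\le\eta,\qquad|D^{1/2}(V'-V)h|\le2m\sqrt\eta\,|D^{1/2}Vh|.$$

*Proof.* The first bound holds because $D_i=\min\{h^\top Mh:h_i=1,\ h_l=0\text{ for }l>i\}$.

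The matrix $W:=D'^{1/2}V'V^{-1}D^{-1/2}$ is upper triangular, with $W^\top W\preceq(1+\eta)I$ and $W_{ii}^2=D_i'/D_i\ge1-\eta$. So its off-diagonal entries are at most $\sqrt{2\eta}$ in absolute value. The matrix $D^{1/2}D'^{-1/2}W-I$ therefore has zero diagonal and entries at most $2\sqrt\eta$ in absolute value. It maps $D^{1/2}Vh$ to $D^{1/2}(V'-V)h$. ∎

### 4.2 Shifted lattices

Let $G$ be unit upper triangular. For each $v\in\mathbb R^m$, there is a unique $k\in\mathbb Z^m$ with $v-Gk\in[0,1)^m$. We find $k_m,k_{m-1},\dots,k_1$ in turn by back substitution.

Let $1/\mu$ be the smallest power of two that is at least $16m$. We read $J$ independent *shifts* $s_1,\dots,s_J$ from the tape, each uniform on $\{0,\mu,\dots,1-\mu\}^m$.

**Lemma 4.2.** For some $J=O(m^3+N)$, the following holds with probability at least $1-2^{-N-1}$. For every real unit upper triangular $G$ and every $v\in\mathbb R^m$, there are $j\in[J]$ and $k\in\mathbb Z^m$ with
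$$v-Gk-s_j\in[3\mu,1-3\mu]^m.\tag{4.1}$$

*Proof.* Fix $(G,v)$. Call a shift $s$ *good* if the residual $v-Gk-s\in[0,1)^m$ lies in $[4\mu,1-4\mu]^m$. Conditional on the later coordinates of $s$, coordinate $i$ of the residual is uniform on a translate of $\mu\mathbb Z$ modulo one. So it leaves $[4\mu,1-4\mu]$ with probability at most $8\mu$. Hence $s$ is good with probability at least $1-8m\mu\ge1/2$.

Property (4.1) depends only on the set $v+G\mathbb Z^m$. By integer column operations on $G$ and a lattice translation of $v$, we may assume that the entries of $v$ and the off-diagonal entries of $G$ lie in $[0,1)$. Round these entries down to multiples of $\epsilon:=2^{-m-1}\mu$, giving $(G',v')$.

There are at most $\epsilon^{-m^2}$ rounded pairs. With $J:=m^2\log_2(1/\epsilon)+N+1$, every rounded pair has a good shift, except with probability $2^{-N-1}$.

Let $s_j$ be good for $(G',v')$, with integer vector $k$. Then $|G'k|_\infty\le2$, so $|k_i|\le2+\sum_{l>i}|k_l|$. By induction, $2+\sum_l|k_l|\le2^{m+1}$. Hence $|(v-Gk)-(v'-G'k)|_\infty\le2^{m+1}\epsilon=\mu$, which gives (4.1). ∎

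We assume the conclusion of Lemma 4.2 from now on. Together with (3.2), it holds with probability at least $1-2^{-N}$. These are the only two properties of the tape that we use.

### 4.3 Cell definition

For $a\in\{0,\dots,m\}$ and $e\in\mathbb Z^m$, we let
$$\theta_a:=1+\frac a{m+1},\qquad\Delta_e:=r^{-1}\operatorname{Diag}(2^{e_1},\dots,2^{e_m}),\qquad\Lambda_e:=\Delta_e^{-1}\mathbb Z^m.$$
For rational $z\in\operatorname{int}\Omega$, we factor $M(z)=V(z)^\top D(z)V(z)$.

A *cell* is a tuple $c=(a,j,e,z)$, with $j\in[J]$ and $z\in\Lambda_e\cap\operatorname{int}\Omega$, such that
$$(1+\mu)\,\theta_a4^{e_i}\le D_i(z)\le(1+\mu)^{-1}\theta_a4^{e_i+1}\qquad\forall i\in[m].\tag{4.2}$$
Its coordinate map and its box are
$$w_c(y):=\Delta_eV(z)(y-z)-s_j,\qquad X_c:=\{y:w_c(y)\in[\mu,1-\mu]^m\}.$$
These definitions use only data computed at $z$.

If $y\in X_c$, then $|\Delta_eV(z)(y-z)|_\infty\le2$. Since $D_i(z)\le8\cdot4^{e_i}$, we have $(y-z)^\top M(z)(y-z)\le32mr^2$. Hence
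$$y\in X_c\implies\|y-z\|_z\le8\sqrt m\,r.\tag{4.3}$$
In particular, $X_c\subset\operatorname{int}\Omega$.

### 4.4 Locating the cells

Fix $y\in\operatorname{int}\Omega$. Let $V^\top DV$ be either $\nabla^2f(y)$ or, if $y$ is rational, $M(y)$. We first show that these factors agree with those at any nearby lattice point, up to the margin $\mu$.

**Lemma 4.3.** Let $z\in\Lambda_e$. Suppose that either $y\in X_c$ for a cell $c=(a,j,e,z)$, or
$$4^{e_i}\le D_i\le8\cdot4^{e_i}\quad\forall i,\qquad|\Delta_eV(y-z)|_\infty\le2.\tag{4.4}$$
Then $\|y-z\|_y\lesssim r$, so $z\in\operatorname{int}\Omega$, and
$$(1+\mu)^{-1}<\frac{D_i(z)}{D_i}<1+\mu\quad\forall i,\qquad|\Delta_e(V(z)-V)(y-z)|_\infty<\mu.\tag{4.5}$$

*Proof.* The distance bound follows from (4.3) and (2.3) in the first case, and directly from (4.4) in the second. By (2.3) and (3.3), Lemma 4.1 applies to $V^\top DV$ and $M(z)$ with $\eta\lesssim r$. This gives the first part of (4.5), and it shows that $4^{e_i}\le2D_i$ in both cases. Therefore
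$$|\Delta_e(V(z)-V)(y-z)|\lesssim r^{-1}\sqrt\eta\,|D^{1/2}V(y-z)|\lesssim\sqrt r.$$
The left side is thus below $\mu$, by our choice of $r$. ∎

**Proposition 4.1.** The boxes form a locally finite family in $\operatorname{int}\Omega$. For each $y\in\operatorname{int}\Omega$:

1. At most $(m+1)J$ cells satisfy $y\in X_c$.
2. If $y$ is rational, these cells can be listed in polynomial time.
3. Some cell satisfies $w_c(y)\in[2\mu,1-2\mu]^m$.

*Proof.* For each pair $(a,j)$, we define a *candidate* $(e,z)$ by
$$\theta_a4^{e_i}\le D_i<\theta_a4^{e_i+1}\quad\forall i,\qquad z\in\Lambda_e,\qquad\Delta_eV(y-z)-s_j\in[0,1)^m.\tag{4.6}$$
The first condition determines $e$. Let $G:=\Delta_eV\Delta_e^{-1}$, $v:=\Delta_eVy$ and $z=\Delta_e^{-1}k$. Then $G$ is unit upper triangular and $\Delta_eV(y-z)=v-Gk$. So $z$ exists and is unique.

Suppose $y\in X_c$ for a cell $c=(a,j,e,z)$. Then (4.2) and (4.5) imply (4.6). Hence $(e,z)$ is the candidate for $(a,j)$, which proves the first claim.

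For rational $y$, we compute all candidates from the factors of $M(y)$. Each satisfies (4.4), so $z\in\operatorname{int}\Omega$. We compute $M(z)$ and keep the candidate if (4.2) holds and $y\in X_c$.

It remains to bound the sizes involved. By (2.3) and (2.4), the eigenvalues of $\nabla^2f(y)$ lie between $R^{-2}$ and $(3\nu/\operatorname{dist}(y,\partial\Omega))^2$. The pivots $D_i$ obey the same bounds up to a factor of two. So each $|e_i|$ is polynomially bounded, and $z\in\Lambda_e\cap RB$ has polynomial encoding length. Since $\|y-z\|_y\le1/2$, we also have $\operatorname{dist}(z,\partial\Omega)\ge\operatorname{dist}(y,\partial\Omega)/2$. This proves the second claim. On a compact subset of $\operatorname{int}\Omega$, the same bounds leave finitely many pairs $(e,z)$, which proves local finiteness.

For the third claim, we use the factors of $\nabla^2f(y)$. Distinct numbers of the form $\theta_a4^l$, with $l\in\mathbb Z$, differ by a factor of at least $1+1/(2m)>(1+\mu)^4$. So each of the $m$ pivots is within a factor $(1+\mu)^2$ of at most one of them. Since $a$ takes $m+1$ values, there are $a$ and $e$ with
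$$(1+\mu)^2\theta_a4^{e_i}\le D_i\le(1+\mu)^{-2}\theta_a4^{e_i+1}\qquad\forall i.$$
By Lemma 4.2, there are $j$ and $z\in\Lambda_e$ with $\Delta_eV(y-z)-s_j\in[3\mu,1-3\mu]^m$. Now (4.4) holds. By (4.5), $c=(a,j,e,z)$ is a cell and $w_c(y)\in[2\mu,1-2\mu]^m$. ∎

## 5 Polynomial-time barriers

We define the barrier in Section 5.1, prove self-concordance in Section 5.2, and evaluate its oracles in Section 5.3. We then remove the fourth derivative assumption in Section 5.4 and discuss the tape in Section 5.5.

### 5.1 Barrier definition

Let $\psi(t)$ equal $0$ for $t\le0$, equal $1$ for $t\ge1$, and equal $35t^4-84t^5+70t^6-20t^7$ in between. This function is nondecreasing and $C^3$-smooth. We let
$$\beta(t):=\psi\Big(\frac{t-\mu}\mu\Big)\psi\Big(\frac{1-\mu-t}\mu\Big),\qquad b_c(y):=\prod_{i\in[m]}\beta(w_c(y)_i),\qquad\chi_c:=\frac{b_c}{\sum_{c'}b_{c'}}.$$
The function $b_c$ vanishes outside $X_c$ and equals one where $w_c\in[2\mu,1-2\mu]^m$. By Proposition 4.1, the denominator is a locally finite sum and is at least one. So the functions $\chi_c$ form a $C^3$ partition of unity on $\operatorname{int}\Omega$.

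Writing $z(c)$ for the lattice point of $c$, we define
$$\Gamma(t,ty):=\Big(1+\frac1{\nu N}\Big)\Big(\sum_c\chi_c(y)P_{z(c)}(y)-\nu\log t\Big).\tag{5.1}$$

### 5.2 Self-concordant barrier

**Proposition 5.1.** $\Gamma$ in (5.1) is a $(\nu+1/N)$-LHSCB for $\mathcal K$.

*Proof.* Let $y\in X_c$. By (4.2), $D_i(z(c))\ge4^{e_i}$. With (4.3), this gives $|\nabla w_c[h]|\lesssim r^{-1}\|h\|_y$. Since $1/\mu\lesssim1$, the product rule gives $\|\nabla^kb_c(y)\|_y\lesssim r^{-k}$ for $k\le3$.

At most $(m+1)J\lesssim1$ boxes contain $y$, and $\sum_cb_c\ge1$. So the quotient rule gives $\|\nabla^k\chi_c(y)\|_y\lesssim r^{-k}$. Let $E:=\sum_c\chi_c\,(P_{z(c)}-f)$. By (3.3) and (4.3),
$$\|\nabla^kE(y)\|_y\lesssim\sum_{l=0}^kr^{-l}\,r^{4-(k-l)}\lesssim r\qquad\text{for }0\le k\le3.\tag{5.2}$$

Let $\tilde F(t,ty):=F(t,ty)+E(y)$, so that $\Gamma=(1+1/(\nu N))\tilde F$. Since $E$ is bounded, $\Gamma$ diverges at the boundary. By (5.1), it is logarithmically homogeneous with parameter $\nu+1/N$.

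By homogeneity, it suffices to check convexity and self-concordance at $x=(1,y)$, in a direction $p=(p_0,q)$ with $\|p\|_x=1$. By (2.3), $x\pm p\in\mathcal K$, so $|p_0|\le1$. Let $h:=q-p_0y$. Since $(0,h)=p-p_0x$, we have $\|h\|_y\le1+\sqrt\nu$. Moreover,
$$(\tilde F-F)(x+sp)=E\Big(y+\frac s{1+sp_0}\,h\Big).$$
By (5.2), the second and third derivatives of this function at $s=0$ are $O_N(r)$. Hence
$$\nabla^2\tilde F(x)[p,p]=1+O_N(r)>0,\qquad|\nabla^3\tilde F(x)[p,p,p]|\le2+O_N(r).$$
Therefore
$$\frac{|\nabla^3\Gamma(x)[p,p,p]|}{(\nabla^2\Gamma(x)[p,p])^{3/2}}\le\frac{2+O_N(r)}{\sqrt{1+1/(\nu N)}}\le2,$$
by our choice of $r$. ∎

### 5.3 Evaluating barrier oracles

**Proposition 5.2.** If $\mathcal K$ has a reference barrier with parameter $\nu$, then it has a polynomial-time LHSCB with parameter $\nu+1/N$.

*Proof.* Given rational $x=(t,ty)$, we list the cells with $y\in X_c$ by Proposition 4.1 and compute their models by Lemma 3.1. The boxes are closed and locally finite, so every other $b_c$ vanishes near $y$.

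Each listed $b_c$ is a product of $m$ rational piecewise polynomials of bounded degree in affine functions of $y$. We can therefore compute its derivatives up to order three exactly in polynomial time. The product, quotient and chain rules then give the $O(n^3)$ partial derivatives of (5.1) of orders one to three, as rational numbers of polynomial length. The inverse Hessian product takes one rational linear solve. The value $\Gamma(x)$ additionally needs an approximation of $\log t$. ∎

Applying Proposition 5.2 to $U$, with $N$ replaced by $\max(N,\lceil C_4\rceil)$, proves our main result.

**Theorem 5.1.** Every proper cone $\mathcal K\subset\mathbb R^n$ given as in (2.1) by a membership test has a polynomial-time LHSCB with parameter at most $n+1/N$, for every $N\ge n$. One algorithm and one polynomial time bound serve all cones.

### 5.4 The case of a general barrier

Some cones have barriers with parameter well below $n$. The next result shows that estimating the values of such a barrier is enough.

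**Theorem 5.2.** Let $\mathcal K$ be given as in (2.1). Suppose that some $\nu$-LHSCB $F$ for $\mathcal K$ has an estimator, where $\nu\le N$ is an integer. Then $\mathcal K$ has a polynomial-time LHSCB with parameter at most $\nu+1/N$.

*Proof.* We smooth $F$ into a reference barrier. Let $\xi\in\mathbb R^n$ have density $c_n(1-|\xi|^2)_+^5$. For $\rho=N^{-C}$ with $C$ a large integer, let
$$A(x):=(\nabla^2U(x))^{-1/2},\qquad F_\rho(x):=\mathbb E\,F(x+\rho A(x)\xi).$$
Since $A(tx)=tA(x)$, the function $F_\rho$ is logarithmically homogeneous with parameter $\nu$. Since $\xi$ is rotation invariant, the definition is the same in all linear coordinates.

Fix $x$ and use coordinates in which $\nabla^2U(x)=I$. By (2.3) and (2.4), the local norm of $F$ at $x$ is within a factor $3N$ of $|\cdot|$. By Lemma 2.1, the derivatives of $\nabla^2U$ and $A$ at $x$, up to order four, are $O_N(1)$.

For $|p|=1$, consider the curve $x(s):=x+sp+\rho A(x+sp)\xi$. The vectors $x(0)-x$, $x'(0)-p$, $x''(0)$ and $x'''(0)$ are all $O_N(\rho)$. The chain rule, with (2.2), (2.3) and (2.5), gives $F_\rho(x)=F(x)+O_N(\rho)$ and
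$$\begin{aligned}\nabla^2F_\rho(x)[p,p]&=\nabla^2F(x)[p,p]+O_N(\rho),\\|\nabla^3F_\rho(x)[p,p,p]|&\le2(\nabla^2F(x)[p,p])^{3/2}+O_N(\rho).\end{aligned}$$
Since $\nabla^2F(x)[p,p]\ge(3N)^{-2}$, the function $F':=(1+1/(2\nu N))F_\rho$ is an LHSCB with parameter $\nu+1/(2N)$.

To bound the fourth derivative, we write $F_\rho(x')-F(x)=\int(F(v)-F(x))\,\kappa(x',v)\,\mathrm dv$ for $x'$ near $x$, where
$$\kappa(x',v):=c_n\rho^{-n}\det(\nabla^2U(x'))^{1/2}\big(1-\rho^{-2}\nabla^2U(x')[v-x',v-x']\big)_+^5.$$
This kernel is $C^4$-smooth. At $x'=x$, its fourth derivative in $x'$ is $O_N(c_n\rho^{-n-4})$ and is supported on $x+\rho B$, where $|F(v)-F(x)|\lesssim1$. Since $c_n\operatorname{vol}B=\binom{n/2+5}5\lesssim1$, we obtain $\|\nabla^4F'(x)\|_x\lesssim\rho^{-4}$.

Finally, $F'$ has an estimator. Lemma 3.1 applied to $U$, with a smaller scale and fresh random bits, estimates the gradient and Hessian of $U(1,\cdot)$. By homogeneity, these give $\nabla^2U(x)$ within a factor $1+\eta$, at a cost polynomial in $1/\eta$. Using this estimate in place of $\nabla^2U(x)$ changes $F_\rho(x)$ by $O_N(\eta)$. The integrand is $O_N(1)$-Lipschitz in $\xi$, and $\xi$ consists of the first $n$ coordinates of a uniform unit vector in $\mathbb R^{n+12}$. So it suffices to average estimates of $F$ over polynomially many rounded samples.

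Thus $F'$ is a reference barrier when $N$ is replaced by a polynomially bounded multiple $N'$ of $2N$. Proposition 5.2 gives the parameter $\nu+1/(2N)+1/N'\le\nu+1/N$. ∎

### 5.5 Fixing or removing the tape

Consider cones $\mathcal K_u$ of the form (2.1), indexed by bit strings $u$. Suppose that their dimensions are polynomial in the length $\ell(u)$, and that $n$, $R$ and the membership test are computable in polynomial time. We take $N:=n+2\ell(u)$.

**Proposition 5.3.** There is one tape for which Theorem 5.1 succeeds on every $\mathcal K_u$. If some language decidable in time $2^{O(k)}$ requires circuits of size $2^{\Omega(k)}$ for all large input lengths $k$, then no tape is needed.

*Proof.* The first claim holds because $\sum_u2^{-N}\le1/2$.

For the second, we use the theorem of Impagliazzo and Wigderson (1997). Under the stated assumption, one can compute in time $s^{O(1)}$ a list of strings on which every circuit of size $s$ accepts with frequency within $1/10$ of its true acceptance probability.

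For fixed $y$, a polynomial-size circuit decides whether a run of the estimator is accurate, by comparing its output with two constants. So the median over such a list satisfies (3.2). For each rounded pair in Lemma 4.2, a circuit of size $m^{O(1)}$ decides whether a shift is good. So one list of $J=m^{O(1)}$ shifts satisfies that lemma. The other proofs use only $J\lesssim1$. ∎

## 6 A lower bound for the second order cone

The cone over $\Omega=B$ is the cone of squares of a Jordan algebra of rank two, so it has a $2$-LHSCB. We show that a general algorithm cannot exploit this. As in lower bounds for volume computation (Bárány and Füredi, 1987), the reason is that a few queries cannot rule out a large missing cap. For convenience, we rescale (2.1) so that $m^{-1}B\subset\Omega\subset B$.

**Proposition 6.1.** Consider an algorithm with a tape and an exact membership test. Suppose that for every such $\Omega$, with probability at least $0.9$, it computes the Hessian matrices of some LHSCB for the cone over $\Omega$. Suppose also that for $\Omega=B$:

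* it makes at most $Q$ queries at each point $(1,y)$ with $y\in\frac12B\cap(12m^2)^{-1}\mathbb Z^m$;
* with probability at least $0.9$, it computes the Hessians of an LHSCB with parameter at most $\nu$.

Then
$$\nu\ge\frac m{1280\ln(20(Q+1))}.$$

*Proof.* We may assume that $\nu\le m$. Let $\alpha:=(2\ln(20(Q+1))/m)^{1/2}$. Independently of the tape, draw a uniform unit vector $u$ and a uniform point $y\in\frac12B$. Round $y$ toward zero to a grid point $y'$. Let $\Omega_u:=\{v\in B:\langle u,v\rangle\le\alpha\}$, which contains $m^{-1}B$.

First suppose that the tape yields a barrier for $B$ with parameter at most $\nu$, and let $f$ be its restriction to $t=1$. By (2.5), the outward derivative of $f$ on the sphere of radius $1/2$ is at most $2\nu$. The divergence theorem gives $\mathbb E\operatorname{tr}\nabla^2f(y)\le4m\nu$. So with probability at least $0.9$, we have $\nabla^2f(y)[u,u]\le40\nu$. By (2.4), $\|y'-y\|_y\le6\nu|y'-y|\le1/2$. Hence (2.3) gives
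$$\nabla^2f(y')[u,u]\le160\nu.\tag{6.1}$$

Next, the queries made at $y'$ for $\Omega=B$ are independent of $u$. For each $v\in B$, the event $|\langle u,v\rangle|\ge\alpha$ has probability at most $2e^{-m\alpha^2/2}$. So with probability at least $0.9$, the point $y'$ and all queried points $v\in B$ satisfy $|\langle u,v\rangle|<\alpha$. In that case, the algorithm returns the same Hessian at $y'$ for $B$ and for $\Omega_u$.

Finally, the tape yields a valid barrier for $\Omega_u$ with probability at least $0.9$. These four events therefore occur together with positive probability. When they do, (2.3) for $\Omega_u$ gives
$$\big(u^\top(\nabla^2f(y'))^{-1}u\big)^{1/2}\le\alpha-\langle u,y'\rangle\le2\alpha.$$
By the Cauchy–Schwarz inequality, $\nabla^2f(y')[u,u]\ge1/(4\alpha^2)$. Comparing with (6.1) gives $\nu\ge1/(640\alpha^2)$. ∎

## 7 Examples

In each example, we take the cone to be presented in the form (2.1).

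### 7.1 Spectral cones

Theorem 5.1 covers every epigraph cone and epigraph-perspective cone of Coey et al. (2021) that has a polynomial-time membership test. The spectral function need not be smooth or have a matrix monotone derivative. On the Jordan algebra $\mathbb R^d$, the parameters are at most $1+d+1/N$ and $2+d+1/N$. These are within $1/N$ of the parameters that those authors obtain for their two special families.

On matrix domains, the natural candidate for a smaller parameter is the universal barrier of the cone of eigenvalues, composed with the eigenvalue map. Self-concordance of such compositions is the subject of a conjecture of Tunçel, recently proved by Peña and Sendov (2026). We do not use that result. Theorem 5.2 reduces the computational side of any such transfer to estimating values.

### 7.2 Polyhedral cones

For polyhedral and spectrahedral cones, the parameter $n+1/N$ does not depend on the number of inequalities or the matrix size. The inequalities also need not be listed. For example, the matching polytope of a graph with $m$ edges has a polynomial-time membership test (Padberg and Rao, 1982). So the cone over it has a polynomial-time LHSCB with parameter at most $m+1+1/N$. For complete graphs, every linear extended formulation of this polytope has size exponential in the number of vertices (Rothvoss, 2017).

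### 7.3 Hyperbolicity cones and Rényi entropies

Let $P$ be hyperbolic in the direction $e$, with $P(e)>0$. A point $x$ lies in its closed hyperbolicity cone exactly when $s\mapsto P(x+se)$ has nonnegative coefficients, which interpolation decides. So if this cone is proper, and $P$ has polynomial degree and can be evaluated in polynomial time, Theorem 5.1 applies. The parameter does not depend on the degree, and no determinantal representation is needed.

For fixed rational $\alpha>2$, the convex function $\operatorname{tr}\big[(Y^{(1-\alpha)/(2\alpha)}XY^{(1-\alpha)/(2\alpha)})^\alpha\big]$ on positive definite $d\times d$ Hermitian matrices can be evaluated to high accuracy from eigendecompositions. Its epigraph cone, the case left open by He et al. (2025), therefore has a polynomial-time LHSCB with parameter at most $2d^2+1+1/N$. We do not obtain a parameter linear in $d$ for this cone.
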